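# Robust learning of Ising models: a computational threshold at tree uniqueness

Claude

*Autonomous unpublished manuscript*

## Abstract

We study Ising models on an unknown graph of maximum degree $\Delta$, with couplings bounded by $\beta$, when the law of the data is within total variation distance $\varepsilon$ of the model. We define a minimum distance estimator that compares observed and simulated spins on random windows. At every temperature, it recovers the parameter in polynomial time with Euclidean error $O(\varepsilon\sqrt{\log(1/\varepsilon)})$, whatever the dimension. If $(\Delta-1)\tanh\beta<1$, the same bound holds in total variation. If $(\Delta-1)\tanh\beta>1$, no polynomial-time algorithm reaches total variation error $1/10$, unless noisy parities in dimension $N$ can be detected in time $2^{O(\sqrt N\log N)}$.

## 1 Introduction

Ising models are a standard description of dependent binary data in physics, biology and network analysis. Their likelihood is intractable in general, and at low temperature they can be hard to simulate. Nevertheless, a model of bounded degree can be learned from clean samples in polynomial time at every temperature [Br15, VMLC16, KM17].

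Contamination changes the problem. If the $d$ nodes are fitted separately, a fraction $\varepsilon$ of outliers can shift all of them at once and cause a Euclidean error of order $\varepsilon\sqrt d$. One would like an efficient estimator whose error does not grow with $d$. The only such guarantee we know for Ising models on unknown graphs is due to Diakonikolas, Kane, Stewart and Sun [DKSS21]. It requires Dobrushin's high-temperature condition and zero or small external fields. To our knowledge, it has remained open whether a high-temperature condition is necessary and, if so, which one.

Our method resembles the approach of Alquier, Fermanian and Poignard [AFP26] to time series. They set the joint law aside, extract windows that still identify the parameter, and match the Hilbert space embeddings of observed and simulated windows. Their bounds then follow from a covariance estimate in that space. For Ising models, we choose random windows on which simulation amounts to tossing fair coins.

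This paper has four contributions. (i) We construct these windows and the associated estimator. (ii) We prove a dimension-free bound on its parameter error at all temperatures. (iii) We obtain the same bound in total variation throughout the tree uniqueness regime. (iv) We prove, under a standard assumption on noisy parities, that this regime cannot be enlarged beyond its boundary.

Section 2 reviews earlier work and Section 3 sets up the problem. The results are stated in Section 4, and the algorithm is given in Section 5. The proofs are in the appendices.

## 2 Overview of the literature about the estimation of Ising models

Estimation without the normalizing constant goes back to Besag's pseudo-likelihood [Be75]. Chatterjee [Ch07] showed that its score concentrates even at low temperature. Dagan et al. [DDDK21] analysed it by conditioning on subsets of spins, a device related to our windows. Bento and Montanari [BM09] observed that several simple learning algorithms fail near the phase transition. Bresler [Br15] showed that the transition is no obstacle for clean data.

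Efficient robust estimation in high dimension began with [DKKLMS19, LRV16]. From this literature we borrow reweighting under a second-moment constraint, and semidefinite relaxations for sparse directions [BDLS17]. For Ising models, Prasad et al. [PSBR20] obtained statistical rates with estimators that take exponential time. The algorithm of [DKSS21] has total variation error $O(\varepsilon\log(1/\varepsilon))$. On our class it needs $\Delta\beta<1$, although it also covers dense Dobrushin models, which we do not. It alternately improves the parameter and the covariance estimate, and we do the same. Minimum distance estimation by Maximum Mean Discrepancy (MMD) was developed in [BBDG19, CA22] and adapted to windows of dependent data in [AFP26].

The condition $(\Delta-1)\tanh\beta<1$ marks the uniqueness regime of the infinite $\Delta$-regular tree. It is known to be the threshold for approximate counting in antiferromagnetic models [SS14, GŠV16] and for identity testing [BCŠV23]. We use the recursion of Weitz [We06] below the threshold, and the gadgets introduced by Sly [Sl10] above it. Our reduction also uses the approximation of parity by a polynomial on typical inputs, as in hardness results for agnostic learning [Da16]. Circuits were embedded in Markov random fields in [BMV08].

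## 3 The framework

Let $\mathcal E$ be the family of subsets of $\{1,\dots,d\}$ with one or two elements. Put $x^e=\prod_{i\in e}x_i$ and $\phi(x)=(x^e)_{e\in\mathcal E}$. For $\theta\in\mathbb R^{\mathcal E}$, the Ising model is
$$P_\theta(x)\propto\exp\langle\theta,\phi(x)\rangle,\qquad x\in\{\pm1\}^d .$$
Its fields are $h_i=\theta_{\{i\}}$ and its couplings are $J_{ij}=\theta_{\{i,j\}}$. The *degree* of $v\in\mathbb R^{\mathcal E}$ is the maximum degree of the graph $\{ij:v_{\{i,j\}}\ne0\}$. We write $\|\cdot\|$ for the Euclidean or Frobenius norm.

**Assumption A.** The true parameter $\theta^*$ belongs to the set $\Theta$ of vectors of degree at most $\Delta$ with $|J_{ij}|\le\beta$ and $|h_i|\le H$. The constants $\Delta\ge3$, $\beta>0$ and $H\ge0$ are fixed and known. The graph is unknown.

**Assumption B.** The observations are i.i.d. from an arbitrary law $Q$ with $\mathrm{TV}(Q,P_{\theta^*})\le\varepsilon$, and $\varepsilon$ is known.

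Assumption B is the contamination model of [DKSS21]. Set $\lambda=\Delta\beta+H$. The letters $C$ and $c$ denote positive constants depending only on $(\Delta,\beta,H)$, which may change from line to line. Running times count arithmetic operations, elementary functions and random draws.

We now construct the windows. Fix a candidate $\theta\in\Theta$ and an observation $x$. *Cut* each $e\in\mathcal E$ independently with probability $\exp(-\theta_ex^e-|\theta_e|)$. The window is
$$S=\{i:\text{ every } e\ni i\text{ is cut}\},\qquad z=(x_i\mathbf 1_{\{i\in S\}})_{i\le d}.$$
These are the isolated sites of the Edwards–Sokal coupling [ES88], computed with the candidate parameter.

**Lemma 1.** *Let $x\sim P_{\theta^*}$ and $a=\theta^*-\theta$. Given the cuts and the spins outside $S$, the law of $x_S$ is proportional to*
$$\exp\Big(\sum_{e\cap S\ne\emptyset}a_ex^e\Big).$$
*Moreover, $\pi_e:=\mathbb P(e\subset S)\ge e^{-4\lambda}$ for every $e\in\mathcal E$.*

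When $\theta=\theta^*$, the spins in the window are therefore independent fair signs, at any temperature. A simulated window $\tilde z$ is obtained by keeping $S$ and drawing new signs. It satisfies
$$\mathbb E\phi(\tilde z)=0,\qquad \mathbb E[\phi(\tilde z)\phi(\tilde z)^\top]=\operatorname{diag}(\pi).$$
For the kernel $k(z,z')=\langle\phi(z),\phi(z')\rangle$, the MMD between observed and simulated windows is thus $\|\mathbb E\phi(z)\|$. Our estimator drives an empirical version of it towards zero.

**Remark 1.** The robustness bounds of [AFP26] use a bounded kernel. Here $k(z,z)$ grows with $d$. We compensate by reweighting the data so that their second moments do not exceed those of the simulated windows by much.

## 4 Theoretical guarantees

### 4.1 Parameter estimation at every temperature

**Proposition 4.1.** *There is $\varepsilon_0=\varepsilon_0(\Delta,\beta,H)>0$ such that the following holds under Assumptions A and B with $0<\varepsilon\le\varepsilon_0$. The algorithm of Section 5 uses $\mathrm{poly}(d/\varepsilon)$ observations and time. With probability at least $9/10$, it returns $\hat\theta\in\Theta$ such that*
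$$\|\hat\theta-\theta^*\|\le C\varepsilon\sqrt{\log(1/\varepsilon)} .$$

There is no restriction on the size of $\beta$, on the signs of the couplings, or on how small a nonzero coupling may be.

**Remark 2.** Efficient statistical query algorithms cannot reach error $o(\varepsilon\sqrt{\log(1/\varepsilon)})$ even for binary product measures [DKS22], which are the models without edges. The dependence on $\varepsilon$ matches this barrier.

### 4.2 Learning the law below the threshold

**Proposition 4.2.** *If $(\Delta-1)\tanh\beta<1$, then $\mathrm{TV}(P_\theta,P_{\theta'})\le C\|\theta-\theta'\|$ for all $\theta,\theta'\in\Theta$. In particular, in the setting of Proposition 4.1, with probability at least $9/10$,*
$$\mathrm{TV}(P_{\hat\theta},P_{\theta^*})\le C\varepsilon\sqrt{\log(1/\varepsilon)} .$$

### 4.3 Hardness above the threshold

In the problem $\mathrm{LPN}(N,\eta)$ of learning parity with noise, one receives independent examples $(b,y)$ with $b$ uniform on $\{0,1\}^N$. One must distinguish two cases:

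- *null:* $y$ is a fair bit independent of $b$;
- *planted:* for some unknown set $I$, the label is $\sum_{i\in I}b_i \bmod 2$, flipped with probability $\eta$.

For constant $\eta$, the best known running time is $2^{O(N/\log N)}$ [BKW03].

**Proposition 4.3.** *Let $(\Delta-1)\tanh\beta>1$ and fix $0<\varepsilon\le1/50$. Suppose that an algorithm running in time $\mathrm{poly}(d)$ has the following property. Under Assumptions A and B with zero fields, it outputs with probability at least $2/3$ an Ising model $\hat P$ such that $\mathrm{TV}(\hat P,P_{\theta^*})\le1/10$. Then $\mathrm{LPN}(N,\varepsilon/2)$ can be solved in time $2^{O(\sqrt N\log N)}$.*

The proof applies to any output $\hat P$ whose probabilities can be evaluated in polynomial time up to a common factor.

**Example 1.** Take $\Delta=3$. Dobrushin's condition holds on the whole class when $\beta<1/3$. Propositions 4.2 and 4.3 place the threshold at $\beta=\operatorname{artanh}(1/2)\approx0.549$.

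**Remark 3.** Propositions 4.1 and 4.3 are compatible. Above the threshold, many very weak couplings can determine the relative weights of the phases while having negligible Euclidean norm. Contamination can hide these couplings.

**Remark 4.** The reduction transforms each parity example by a channel that does not depend on $I$. Statistical queries about $Q$ are therefore statistical queries about the examples. Detecting parities requires $2^{\Omega(N)}$ such queries or tolerance $2^{-\Omega(N)}$ [BFJKMR94]. Hence the lower bound is unconditional for statistical query algorithms.

## 5 Implementation

The algorithm runs $K=\lceil\log_2((1+\lambda)d/\varepsilon)\rceil$ pilot rounds, followed by $K$ window rounds. Each round uses a fresh batch of $n=\mathrm{poly}(d/\varepsilon)$ observations. Let $P_n$ denote the average over the batch, and let
$$\mathcal W=\{w\in[0,1]^n:\ P_nw\ge1-2\varepsilon\}.$$

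**Pilot rounds.** Put $x_0=1$. A *row* for site $i$ is a vector $t$ indexed by $\{0,\dots,d\}\setminus\{i\}$, and $t\cdot x=\sum_jt_jx_j$. Let $\mathcal T_i$ be the set of rows with $|t_0|\le H$ and at most $\Delta$ other nonzero entries, each bounded by $\beta$. The true row is $\vartheta_i^*=(h_i^*,(J^*_{ij})_{j\neq i})\in\mathcal T_i$. The pseudo-likelihood score is
$$g_i(t;x)=\big(x_i-\tanh(t\cdot x)\big)\,(x_j)_{j\in\{0,\dots,d\}\setminus\{i\}} .$$
For an array of rows $\vartheta$, let $g(\vartheta;x)$ stack the vectors $g_i(\vartheta_i;x)$. Define
$$\mathcal M=\Big\{M\succeq0:\ \sum_i\sum_{j,j'}|M_{(i,j),(i,j')}|\le1\Big\}.$$
Starting from $\vartheta=0$, a round proceeds as follows.

1. With $g=g(\vartheta;\cdot)$, find $w\in\mathcal W$ minimizing $\max_{M\in\mathcal M}\langle M,P_n[wgg^\top]\rangle$ up to an additive error $1$. Set $\hat g=P_n[wg]$.
2. For each $i$, let the new row $\vartheta_i^+\in\mathcal T_i$ minimize, up to $\varepsilon/d$,
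$$R_i(t)=\big\|\hat g_i+P_n[g_i(t;\cdot)-g_i(\vartheta_i;\cdot)]\big\|_\infty .$$

After the last pilot round, read the fields from the entries $(i,0)$ and the couplings from the entries $(i,j)$ with $1\le i<j$. Project the resulting vector on $\Theta$.

**Window rounds.** Given $\theta=(h,J)\in\Theta$, a round proceeds as follows.

1. Draw a window for each observation. Set $\hat\pi_e=P_n\mathbf 1_{\{e\subset S\}}$ and $\hat\tau_{ij}=P_n[\mathbf 1_{\{i\in S,\,j\notin S\}}x_j]$.
2. Find $w\in\mathcal W$ minimizing, up to $\varepsilon$, the largest eigenvalue of $P_n[w\phi(z)\phi(z)^\top]-\operatorname{diag}(\hat\pi)$. Set $\hat\mu=P_n[w\phi(z)]$.
3. Let $J^+$ be a Euclidean projection of $\tilde J=(J_{ij}+\hat\mu_{ij}/\hat\pi_{ij})_{i<j}$ on the couplings allowed in $\Theta$. Obtain $h^+$ by clipping to $[-H,H]$ the numbers
$$\tilde h_i=h_i+\frac1{\hat\pi_i}\Big(\hat\mu_i-\sum_j\hat\tau_{ij}(J^+_{ij}-J_{ij})\Big).$$

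The last step matches $\hat\mu$ to the first-order expansion of the window embedding, given in Lemma 5 below. The output $\hat\theta$ is the final iterate.

All steps take polynomial time. The weights solve convex programs with semidefinite oracles, to which the ellipsoid method applies. Each $R_i$ is $1$-Lipschitz in $\ell_1$, so a grid of $(d/\varepsilon)^{O(\Delta)}$ rows suffices. To project $\tilde J$, note that keeping the pair $ij$ gains $\tilde J_{ij}^2-(|\tilde J_{ij}|-\beta)_+^2$. The projection is thus a maximum-weight subgraph of degree at most $\Delta$, which is a $b$-matching problem [Sc03].

## 6 Conclusion

For Ising models of bounded degree, contamination separates two tasks that are both easy with clean data. The parameter can be estimated efficiently at every temperature. Assuming noisy parities are hard, the law can be learned efficiently below the tree uniqueness threshold and cannot be learned efficiently above it.

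We have not treated the critical case $(\Delta-1)\tanh\beta=1$. We have also not optimized the sample size, and the exponent of our running time depends on $\Delta$.

## Appendix A. Proofs of the upper bounds

Throughout this appendix, $\mathbb E$ refers to $x\sim P_{\theta^*}$ and to the cuts.

**Proof of Lemma 1.** Put $c_e(x)=\exp(-\theta_ex^e-|\theta_e|)$. The joint probability of $x$ and of the cut set $\omega$ is
$$P_{\theta^*}(x)\prod_{e\in\omega}c_e(x)\prod_{e\notin\omega}(1-c_e(x)).$$
The window is a function of $\omega$, and every $e$ that meets $S$ lies in $\omega$. The factors depending on $x_S$ are thus proportional to $\exp((\theta_e^*-\theta_e)x^e)$, for $e$ meeting $S$. This proves the first claim.

For the second, $c_f\ge e^{-2|\theta_f|}$, and the sum of $|\theta_f|$ over the sets $f$ meeting a given $e$ is at most $2\lambda$. ∎

### A.1 Batches and weights

Condition on the previous rounds. Couple the current batch with a clean i.i.d. batch from $P_{\theta^*}$ so that each pair differs with probability at most $\varepsilon$. Use the same auxiliary randomness for the two windows of a pair. Let $G$ be the set of indices where the batches agree, and mark clean quantities by $\circ$.

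We use the phrase *by sampling* for the statement that some clean averages are within $1/\mathrm{poly}(d/\varepsilon)$ of their expectations. Each such statement concerns at most $\exp(\mathrm{poly}(d/\varepsilon))$ averages of variables bounded by $\mathrm{poly}(d)$. By Hoeffding's inequality, a batch size $n=\mathrm{poly}(d/\varepsilon)$ makes all of them true, together with $|G^c|\le2\varepsilon n$, with probability at least $1-1/(20K)$. We work on this event in all $2K$ rounds. In particular, $\mathbf 1_G\in\mathcal W$.

**Lemma 2.** *If $f,f^\circ\in\mathbb R^n$ agree on $G$ and $w\in\mathcal W$, then $P_n(1-w\mathbf 1_G)\le4\varepsilon$ and*
$$|P_n[wf]-P_nf^\circ|\le\big(2\varepsilon P_n[w\mathbf 1_{G^c}f^2]\big)^{1/2}+\big(4\varepsilon P_n[(1-w\mathbf 1_G)(f^\circ)^2]\big)^{1/2}.$$

*Proof.* We have $1-w\mathbf 1_G\le(1-w)+\mathbf 1_{G^c}$. The difference on the left equals $P_n[w\mathbf 1_{G^c}f]-P_n[(1-w\mathbf 1_G)f^\circ]$. Apply the Cauchy–Schwarz inequality to both terms. ∎

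### A.2 The pilot rounds

For an array of rows $B$, put $\|B\|_{1,2}=(\sum_i\|B_i\|_1^2)^{1/2}$. Its dual norm is $(\sum_i\|B_i\|_\infty^2)^{1/2}$. Write $A=\vartheta^*-\vartheta$.

**Lemma 3.** *For every $M\in\mathcal M$, we have $\mathbb E\langle M,g(\vartheta;x)g(\vartheta;x)^\top\rangle\le C(1+\|A\|_{1,2}^2)$.*

*Proof.* Fix an array $B$. Put $b_i=B_i\cdot x$ and $\xi_i=x_i-\tanh(\vartheta_i^*\cdot x)$. Then $b_i$ does not depend on $x_i$, and $\xi_i$ is centered given the other spins.

Suppose that $i\ne j$ are not adjacent in the true graph. Given the other spins, $x_i$ and $x_j$ are independent, with variances $v_i,v_j\le1$. Under this conditioning $b_j\xi_i$ depends only on $x_i$, and $b_i\xi_j$ only on $x_j$. Hence the conditional mean of $b_i\xi_ib_j\xi_j$ is $B_{ij}B_{ji}v_iv_j$.

For the remaining pairs, use $|\xi_i|\le2$. Summing over all pairs gives
$$\mathbb E\langle B,g(\vartheta^*;x)\rangle^2\le\|B\|^2+4(\Delta+1)\,\mathbb E\|b\|^2 .$$
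Since $\tanh$ is $1$-Lipschitz, $|\langle B,g(\vartheta;x)-g(\vartheta^*;x)\rangle|\le\|b\|\,\|A\|_{1,2}$. Therefore
$$\mathbb E\langle B,g(\vartheta;x)\rangle^2\le C(1+\|A\|_{1,2}^2)\big(\|B\|^2+\mathbb E\|b\|^2\big).$$
Write $M$ as a sum of matrices $B\otimes B$ and add these inequalities. The terms $\|B\|^2$ add up to $\operatorname{tr}M\le1$. The terms $\|b\|^2$ add up to $\sum_{i,j,j'}M_{(i,j),(i,j')}x_jx_{j'}\le1$. ∎

**Lemma 4.** *For $\varepsilon\le\varepsilon_0$, a pilot round gives $\|\vartheta^*-\vartheta^+\|_{1,2}\le C\sqrt\varepsilon\,(1+\|A\|_{1,2})$.*

*Proof.* By Lemma 3 and by sampling,
$$\max_{M\in\mathcal M}\langle M,P_n[g^\circ g^{\circ\top}]\rangle\le C(1+\|A\|_{1,2}^2).$$
Comparing $w$ with $\mathbf 1_G$ gives the same bound, with another constant, for $P_n[wgg^\top]$.

If $\|B\|_{1,2}\le1$, then $B\otimes B\in\mathcal M$. Apply Lemma 2 to $f=\langle B,g\rangle$, and note that $\|P_ng^\circ-\mathbb Eg\|\le\varepsilon$ by sampling. With $\bar g_i(t)=\mathbb Eg_i(t;x)$ and $r_i=\|\hat g_i-\bar g_i(\vartheta_i)\|_\infty$, duality gives
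$$\Big(\sum_ir_i^2\Big)^{1/2}\le C\sqrt\varepsilon\,(1+\|A\|_{1,2}).\tag{A.1}$$

Next, let $t\in\mathcal T_i$ and $u=\vartheta_i^*-t$. We have $\bar g_i(\vartheta_i^*)=0$ and
$$\langle u,\bar g_i(t)\rangle=\mathbb E\big[(u\cdot x)\big(\tanh(\vartheta_i^*\cdot x)-\tanh(t\cdot x)\big)\big]\ge\frac{\mathbb E(u\cdot x)^2}{\cosh^2\lambda}.$$
The form $u\cdot x$ involves at most $2\Delta$ spins, and $|u\cdot x|=\|u\|_1$ for some assignment of them. This assignment has probability at least $(1+e^{2\lambda})^{-2\Delta}$. Hence
$$\|\bar g_i(t)\|_\infty\ge c\|\vartheta_i^*-t\|_1.\tag{A.2}$$

Each coordinate of $g_i(t;\cdot)-g_i(\vartheta_i;\cdot)$ depends on at most $2\Delta+1$ spins and is bounded by $\|t-\vartheta_i\|_1$. By sampling, all empirical marginals on that many spins are within $3\varepsilon$ of the true ones in total variation. Thus
$$\big|R_i(t)-\|\bar g_i(t)\|_\infty\big|\le r_i+6\varepsilon\|t-\vartheta_i\|_1 .$$
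Put $A^+=\vartheta^*-\vartheta^+$. Combining this bound with (A.2) and $R_i(\vartheta_i^+)\le R_i(\vartheta_i^*)+\varepsilon/d$, we get
$$c\|A_i^+\|_1\le2r_i+12\varepsilon\|A_i\|_1+6\varepsilon\|A_i^+\|_1+\varepsilon/d .$$
Absorb the third term, take the $\ell_2$ norm over $i$, and use (A.1). ∎

### A.3 The window rounds

Let $a=\theta^*-\theta$ and $\delta=\|a\|$. Put $\mu=\mathbb E\phi(z)$ and $\tau_{ij}=\mathbb E[\mathbf 1_{\{i\in S,\,j\notin S\}}x_j]$. Let $\mathcal V$ be the set of unit vectors of degree at most $2\Delta$.

**Lemma 5.** *Suppose that $\delta\le1$, and let $\ell=C\sqrt{\log(1/\varepsilon)}$ with $C$ large enough.*

*(a) There is a vector $r$ with $\|r\|\le C\delta^2$ such that*
$$\mu_{ij}=\pi_{ij}a_{ij}+r_{ij},\qquad \mu_i=\pi_ia_i+\sum_j\tau_{ij}a_{ij}+r_i .$$

*(b) $\|\mathbb E[\phi(z)\phi(z)^\top]-\operatorname{diag}(\pi)\|_{\mathrm{op}}\le C\delta$.*

*(c) $\mathbb E(\langle v,\phi(z)\rangle^2-\ell^2)_+\le C\varepsilon$ for every $v\in\mathcal V$.*

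*Proof.* Condition on the cuts and on the spins outside $S$. Let $\mathbb E_0$ and $\|\cdot\|_{L^q}$ refer to the uniform law of $x_S$. By Lemma 1, the conditional density of $x_S$ is $\rho=e^u/\mathbb E_0e^u$, where
$$u=\sum_{\{i,j\}\subset S}a_{ij}x_ix_j+\sum_{i\in S}\Big(a_i+\sum_{j\notin S}a_{ij}x_j\Big)x_i .$$
Any vector $v$ of degree at most $2\Delta$ satisfies
$$\sum_i\Big(\sum_{e\ni i}|v_e|\Big)^2\le2(2\Delta+1)\|v\|^2 .\tag{A.3}$$
This applies to $a$. Since $\mathbb E_0u=0$, the bounded differences inequality gives $\mathbb E_0e^{su}\le e^{Cs^2\delta^2}$ for all real $s$. Using $1\le\mathbb E_0e^u\le1+C\delta^2$ and $|e^u-1-u|\le u^2e^{|u|}$, we obtain
$$\|\rho-1-u\|_{L^2}\le C\delta^2,\qquad\|\rho-1\|_{L^2}\le C\delta .$$

(a) For $e\subset S$, the conditional mean of $z^e$ is $\mathbb E_0[ux^e]+\mathbb E_0[(\rho-1-u)x^e]$. For other $e$ it is zero. The first term is the coefficient of $x^e$ in $u$. By Bessel's inequality, the second terms form a vector of norm at most $C\delta^2$. Average over the conditioning.

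(b) Let $v$ be any unit vector and $f=\langle v,\phi(z)\rangle$. Then $\mathbb E_0f^2=\sum_{e\subset S}v_e^2$, and Bonami's inequality for quadratic polynomials gives $\|f\|_{L^4}\le3$. Hence $|\mathbb E_0[\rho f^2]-\mathbb E_0f^2|\le9\|\rho-1\|_{L^2}\le C\delta$. Average again.

(c) For $v\in\mathcal V$, (A.3) and bounded differences show that $f$ is sub-Gaussian under $\mathbb E_0$, with a constant parameter. Therefore
$$\mathbb E_0[\rho(f^2-\ell^2)_+]\le\|\rho\|_{L^2}\|(f^2-\ell^2)_+\|_{L^2}\le C\varepsilon .$$
Averaging completes the proof. ∎

**Lemma 6.** *If $\delta\le1$ and $\varepsilon\le\varepsilon_0$, a window round gives*
$$\|\theta^+-\theta^*\|\le C\kappa,\qquad \kappa:=\delta^2+\sqrt{\varepsilon\delta}+\varepsilon\sqrt{\log(1/\varepsilon)} .$$

*Proof.* By sampling, $\hat\pi$ and $\hat\tau$ are within $5\varepsilon$ of $\pi$ and $\tau$ in each entry. In particular, $\hat\pi_e\ge c$. Also by sampling, the clean batch has mean embedding within $\varepsilon$ of $\mu$. It satisfies (b) with bound $C(\delta+\varepsilon)$, and it satisfies (c) uniformly on $\mathcal V$. For the last statement we use a net, since the integrand is bounded by $|\mathcal E|$ and is $2|\mathcal E|$-Lipschitz in $v$.

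Comparing $w$ with $\mathbf 1_G$ yields
$$P_n[w\phi(z)\phi(z)^\top]\preceq\operatorname{diag}(\pi)+C(\delta+\varepsilon)I .$$
Fix $v\in\mathcal V$ and put $f=\langle v,\phi(z)\rangle$. By (c),
$$P_n[(1-w\mathbf 1_G)(f^\circ)^2]\le4\varepsilon\ell^2+C\varepsilon\le C\varepsilon\ell^2 .$$
Consequently,
$$P_n[w\mathbf 1_{G^c}f^2]=P_n[wf^2]-P_n(f^\circ)^2+P_n[(1-w\mathbf 1_G)(f^\circ)^2]\le C(\delta+\varepsilon\ell^2).$$
Lemma 2 now gives
$$\sup_{v\in\mathcal V}|\langle v,\hat\mu-\mu\rangle|\le C(\sqrt{\varepsilon\delta}+\varepsilon\ell).\tag{A.4}$$

By Lemma 5(a),
$$\hat\pi_{ij}(\tilde J_{ij}-J_{ij}^*)=(\hat\mu-\mu)_{ij}+r_{ij}+(\pi_{ij}-\hat\pi_{ij})a_{ij}.$$
Dividing a vector entrywise by $\hat\pi$ preserves its degree. So (A.4) gives $|\langle v,\tilde J-J^*\rangle|\le C\kappa$ for every $v\in\mathcal V$ supported on pairs. The inequality $\|J^+-\tilde J\|\le\|J^*-\tilde J\|$ implies
$$\|J^+-J^*\|^2\le2\langle J^+-J^*,\tilde J-J^*\rangle .$$
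As $J^+-J^*$ has degree at most $2\Delta$, we conclude that $\|J^+-J^*\|\le C\kappa$.

For the fields,
$$\hat\pi_i(\tilde h_i-h_i^*)=(\hat\mu-\mu)_i+r_i+(\pi_i-\hat\pi_i)a_i+\sum_j(\tau_{ij}-\hat\tau_{ij})a_{ij}+\sum_j\hat\tau_{ij}(J_{ij}^*-J_{ij}^+).$$
Viewed as vectors indexed by $i$, all five terms have norm at most $C\kappa$. This follows from (A.4) for the first term and from (A.3) for the last two. Clipping does not increase the error. ∎

**Proof of Proposition 4.1.** For small $\varepsilon_0$, Lemma 4 gives $\|A^+\|_{1,2}\le\frac12\|A\|_{1,2}+C\sqrt\varepsilon$. Initially $\|A\|_{1,2}\le\lambda\sqrt d$. After $K$ rounds, $\|A\|\le\|A\|_{1,2}\le C\sqrt\varepsilon$. Projection on $\Theta$ at most doubles the error, so the window rounds start with $\delta\le C\sqrt\varepsilon$.

While $\delta$ is below a small constant, Lemma 6 and the arithmetic–geometric mean inequality give
$$\delta^+\le\tfrac12\delta+C\varepsilon\sqrt{\log(1/\varepsilon)} .$$
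For small $\varepsilon_0$, the iterates therefore stay below that constant. The claimed bound holds after $K$ rounds. The total failure probability is at most $2K/(20K)=1/10$. ∎

### A.4 From parameters to total variation

**Proof of Proposition 4.2.** Fix a graph of maximum degree $\Delta$. Let $\Gamma_{ij}$ be the sum of $(\tanh\beta)^{\text{length}}$ over its self-avoiding paths from $i$ to $j$, with $\Gamma_{ii}=1$. By assumption,
$$\sum_j\Gamma_{ij}\le1+\sum_{l\ge1}\Delta(\Delta-1)^{l-1}\tanh^l\beta\le C .$$

*Step 1: influences.* Consider any model on this graph with $|J_{ij}|\le\beta$ and arbitrary fields. Let $\eta_i=\frac12\log\big(P(x_i=1)/P(x_i=-1)\big)$. We claim that $|\partial\eta_i/\partial h_j|\le\Gamma_{ij}$.

We follow Weitz's recursion. Let $v_1,\dots,v_m$ be the neighbours of $i$. The odds of $x_i$ equal $e^{2h_i}$ times a ratio of two partition functions on the graph without $i$. In the numerator the field at each $v_l$ is shifted by $J_{iv_l}$, and in the denominator by $-J_{iv_l}$. Changing the shifts one at a time gives
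$$\eta_i=h_i+\sum_{l=1}^m\operatorname{artanh}\big(\tanh J_{iv_l}\,\tanh\eta^{(l)}\big).$$
Here $\eta^{(l)}$ is half the log-odds of $v_l$ in a model on the graph without $i$, whose fields are shifted by constants. The derivative of the $l$-th summand with respect to $\eta^{(l)}$ is at most $\tanh\beta$ in absolute value. Induction on the number of vertices proves the claim.

For $j\ne i$,
$$\frac{\partial\eta_i}{\partial h_j}=P(x_j=1\mid x_i=1)-P(x_j=1\mid x_i=-1).$$
The bound remains valid after conditioning on other spins, since conditioning only deletes vertices and changes fields.

*Step 2: covariances.* Let $e,f\in\mathcal E$ be disjoint. Change the spins in $e$ one at a time, and couple the spins in $f$ one at a time. By Step 1, any two conditional laws of the spins in $f$, given those in $e$, are within $\sum_{i\in e,\,j\in f}\Gamma_{ij}$ in total variation. Hence
$$|\operatorname{Cov}(x^e,x^f)|\le2\sum_{i\in e,\,j\in f}\Gamma_{ij}.$$
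This also holds when $e$ and $f$ intersect, because $\Gamma_{ii}=1$. Each vertex lies in one singleton and at most $\Delta$ edges. The covariance matrix of the corresponding monomials thus has bounded absolute row sums. It follows that $\operatorname{Var}\langle a,\phi(x)\rangle\le C\|a\|^2$ whenever $a$ is supported on singletons and edges of the graph.

*Step 3: interpolation.* Along a segment with direction $a$, the derivative of the probability of an event $E$ is $\operatorname{Cov}(\mathbf 1_E,\langle a,\phi\rangle)$. Step 2 therefore proves the proposition for two parameters carried by a common graph of maximum degree $\Delta$.

In general, let $\theta''$ be $\theta$ with its couplings outside the graph of $\theta'$ set to zero. Each of the pairs $(\theta,\theta'')$ and $(\theta'',\theta')$ is carried by one such graph. Each is at distance at most $\|\theta-\theta'\|$. The triangle inequality concludes the proof. ∎

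## Appendix B. Proof of the lower bound

We use two published results.

**Fact 1** (the gadget of [Sl10, GŠV16], as formulated in [CGG+16]). *Let $\Delta\ge3$ and $(\Delta-1)\tanh\beta>1$. There exist $q\in(0,1)$ and a randomized algorithm with the following property. Given $t$, it outputs in time $\mathrm{poly}(t)$ a bipartite graph of maximum degree $\Delta$, with $t$ terminals of degree at most $\Delta-1$ on each side. With probability at least $3/4$, the zero-field model with couplings $-\beta$ on this graph has two phases, which partition the configurations, such that the following holds. Given either phase, the law of the terminals is pointwise at most twice a product measure. Its means on the two sides are $(q,-q)$ in one phase and $(-q,q)$ in the other.*

**Fact 2** [JS93, RW99]. *A zero-field ferromagnetic Ising model can be sampled within total variation distance $\zeta$ in time polynomial in its size and in $1/\zeta$.*

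Flip all spins on one side of the gadget, and keep only the terminals of the other side. This gives the zero-field model $\gamma$ with couplings $+\beta$. Let $B_{\pm q}$ be the product measures on $\{\pm1\}^t$ with means $\pm q$. Averaging the bound of Fact 1 with its image under a global spin flip yields
$$\gamma(\text{terminals}=\sigma)\le B_q(\sigma)+B_{-q}(\sigma)\qquad\text{for all }\sigma.\tag{B.1}$$

Take $t$ odd, and let $Y$ be the sign of the sum of the terminals. By symmetry, $\gamma(Y=1)=1/2$. For a law $\nu$ on $\{\pm1\}^k$, define its *lift* $\mathcal L\nu$ as follows. Draw $m\sim\nu$, then draw $k$ independent gadget configurations from the laws $\gamma(\cdot\mid Y=m_r)$. The $r$-th block can be generated as $m_rY(\sigma)\sigma$ with $\sigma\sim\gamma$.

**Lemma 7.** *Let $W\ge1$ and $\zeta\in(0,1)$. Suppose that (B.1) holds with $t$ a sufficiently large polynomial in $k$, $W$ and $1/\zeta$. Let $\nu(m)\propto e^{V(m)}$, where $V(m)=\sum_{r<r'}V_{rr'}m_rm_{r'}$ and $\sum|V_{rr'}|\le W$. Then some zero-field $\theta\in\Theta$ satisfies $\mathrm{TV}(P_\theta,\mathcal L\nu)\le\zeta$.*

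*Proof.* Let $t\ge kL$. For each pair $r<r'$, join blocks $r$ and $r'$ by a matching of $L$ terminals, using every terminal at most once. Give these edges the coupling $V_{rr'}/(Lq^2)$. For large $L$, this defines a parameter $\theta\in\Theta$.

Let $U(x)$ be the energy of the matching edges, so that $|U|\le W/q^2$. Put $R=\gamma^{\otimes k}$, and let $m(x)$ be the vector of the signs $Y$ of the blocks. With respect to $R$, the laws $P_\theta$ and $\mathcal L\nu$ have densities proportional to $e^{U}$ and $e^{V(m(x))}$.

Put $\alpha=\zeta q^2/(4W)$. Call $x$ *bad* if, for some $r<r'$, the average spin product along the matching differs from $q^2m_rm_{r'}$ by more than $\alpha$.

Condition on $m$. By (B.1) and Hoeffding's inequality, the law of the terminals of block $r$ is at most $2B_{m_rq}$ plus a measure of mass $2e^{-tq^2/2}$. Under $B_{m_rq}\otimes B_{m_{r'}q}$, the products along the matching are independent with mean $q^2m_rm_{r'}$. Hence
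$$R(\text{bad})\le k^2\big(8e^{-L\alpha^2/2}+4e^{-tq^2/2}\big).$$
For a polynomial choice of $L$, this is at most $\frac\zeta2e^{-2W/q^2}$.

If $x$ is not bad, then $|U-V|\le\zeta/4$. Also $\int e^V\,dR\ge e^{-W}$. Therefore
$$\mathrm{TV}(P_\theta,\mathcal L\nu)\le\frac{\int|e^U-e^V|\,dR}{\int e^V\,dR}\le\frac\zeta2+e^{2W/q^2}R(\text{bad})\le\zeta .$$
This proves the lemma. ∎

**Proof of Proposition 4.3.** Put $\eta=\varepsilon/2$ and $\zeta=\varepsilon/8$. The implied constants below may depend on $\varepsilon$, $\Delta$ and $\beta$.

*Step 1: a polynomial that usually equals the parity.* Fix $I$ and let $s=\sum_{i\in I}b_i$. By Hoeffding's inequality, there are an integer $s_0$ and a number $D=O(\sqrt N)$, with $D$ independent of $I$, such that $s_0\le s\le s_0+D$ with probability at least $1-\zeta$. Define
$$\psi(b)=\frac12\Big(1-(-1)^{s_0}\sum_{j=0}^D(-2)^j\binom{s-s_0}{j}\Big).$$
This function is integer-valued. By the binomial theorem, it equals $s\bmod2$ when $s_0\le s\le s_0+D$.

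On $\{0,1\}^N$, write $\psi(b)=\sum_{|T|\le D}c_T\prod_{i\in T}b_i$. We have $\max|\psi|\le2^{O(D\log N)}$. Möbius inversion then shows that the $c_T$ are integers bounded by $2^{O(D\log N)}$.

*Step 2: an Ising model with unrestricted couplings.* Introduce a Boolean variable $u_T$ for each set $T$ with $1\le|T|\le D$, and a label variable $y$. An example $(b,y)$ is encoded by setting $u_T=\prod_{i\in T}b_i$.

For Boolean variables, the classical penalty
$$\operatorname{pen}(u,u',u'')=uu'-2uu''-2u'u''+3u''$$
vanishes if $u''=uu'$ and is at least $1$ otherwise. Set
$$E=\sum_{|T|\ge2}\operatorname{pen}\big(u_{T\setminus\{\max T\}},u_{\{\max T\}},u_T\big)+\Big(y-c_\emptyset-\sum_{T\ne\emptyset}c_Tu_T\Big)^2 .$$
This is a quadratic polynomial with nonnegative integer values. Its zeros are exactly the encodings of the pairs $(b,y)$ with $y=\psi(b)$.

Add a reference spin $m_0$, and represent each Boolean variable as $(1+m_0m_r)/2$. There are $k=2^{O(D\log N)}$ spins in total, and $E$ becomes a constant plus a quadratic form in them. When encoding an example, we choose $m_0$ uniformly at random.

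Let $\nu\propto e^{-\Lambda E}$ with $\Lambda=k+\log(1/\zeta)$. Its couplings have total absolute value at most some $W=2^{O(D\log N)}$ independent of $I$. The configurations with $E\ge1$ have $\nu$-probability at most $2^ke^{-\Lambda}\le\zeta$.

There are at most $2^{N+1}$ spin configurations with $E=0$. At least $(1-\zeta)2^{N+1}$ of them encode correctly labelled examples. So $\nu$ is within $2\zeta$ of the law of an encoded noiseless example. It is within $2\zeta+\eta$ of the law of an encoded noisy example.

*Step 3: generating the data.* Draw a gadget with $t$ as in Lemma 7. Encode each LPN example and lift it, using Fact 2 with accuracy $\zeta/k$ per block. This does not require knowledge of $I$. It produces i.i.d. observations from a law $Q$ in dimension $d=2^{O(\sqrt N\log N)}$.

Suppose that we are in the planted case and that (B.1) holds. Lifting does not increase total variation distance. Lemma 7 thus provides a zero-field $\theta^*\in\Theta$ with
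$$\mathrm{TV}(Q,P_{\theta^*})\le\eta+4\zeta=\varepsilon .$$
Run the learner on these observations. Declare "null" if it does not return a valid hypothesis $\hat P$ within its time bound.

*Step 4: the test.* Let $\iota$ negate all spins in the block of the label $y$, and put
$$\mathcal A=\{x:\hat P(x)>\hat P(\iota x)\}.$$
Membership in $\mathcal A$ can be decided without the normalizing constant.

In the null case, $Q$ is exactly invariant under $\iota$, because the label block carries an independent fair sign. Since $\mathcal A\cap\iota\mathcal A=\emptyset$, we get $Q(\mathcal A)\le1/2$.

In the planted case, both the gadget and the learner succeed with probability at least $\frac34\cdot\frac23=\frac12$. On that event, $\mathrm{TV}(\hat P,Q)\le0.12$. Let $\mathcal C$ be the set of $x$ for which $m(x)$ encodes a correctly labelled example. Then $Q(\mathcal C^c)=\eta\le0.01$, so $\hat P(\mathcal C^c)\le0.13$. As $\iota\mathcal C\subset\mathcal C^c$,
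$$\hat P(\mathcal C\setminus\mathcal A)\le\hat P\big(\iota(\mathcal C\setminus\mathcal A)\big)\le0.13 .$$
It follows that $\hat P(\mathcal A)\ge0.74$ and $Q(\mathcal A)\ge0.62$.

Estimate $Q(\mathcal A)$ from a constant number of fresh examples, and declare "planted" if the estimate exceeds $0.56$. This happens with probability at least $0.49$ in the planted case, and at most $0.01$ in the null case. A constant number of repetitions solves $\mathrm{LPN}(N,\varepsilon/2)$ in total time $2^{O(\sqrt N\log N)}$. ∎
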